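\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Improved bounds for sampling colorings of graphs and triangle-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $\eps>0$ and all large $\Delta$, the Glauber dynamics on the proper $q$-colorings of any $n$-vertex graph of maximum degree at most $\Delta$ has relaxation time $O(n)$, provided $q\geq(1+1/\eu+\eps)\Delta$. This lowers the constant $1.809$ of Carlson and Vigoda to $1.368$. For triangle-free graphs we show that $q\geq(1+\eps)\Delta$ suffices. This settles the rapid mixing conjecture for these graphs in its asymptotic form; the previous constant was $1.763$.

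The proofs involve edge ratios like those that Bencs and Regts used to bound chromatic zeros. We use these ratios to show that each color class locally resembles a hard-core model, and then compare the dynamics of the two models.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the number of colors needed to sample a random proper coloring of a graph. Let $G$ be an $n$-vertex graph of maximum degree at most $\Delta$. The \emph{Glauber dynamics} is the Markov chain on the proper $q$-colorings of $G$ that in each step picks a uniformly random vertex and gives it a uniformly random color not used by its neighbors. For $q\geq\Delta+2$ it converges to the uniform distribution. Its \emph{relaxation time} is the inverse of its spectral gap.

A well-known conjecture, going back to the work of Jerrum~\cite{Jer}, says that the chain mixes in polynomial time whenever $q\geq \Delta+2$; see the survey~\cite{FV}. Its asymptotic form asks for the same conclusion when $q\geq(1+\eps)\Delta$ and $\Delta$ is large. Jerrum~\cite{Jer} and Salas and Sokal~\cite{SS} dealt with $q>2\Delta$, and Vigoda~\cite{Vig} with $q>\frac{11}{6}\Delta$. Two decades later Chen, Delcourt, Moitra, Perarnau and Postle~\cite{CDMPP} lowered the constant by about $10^{-5}$. To the best of our knowledge, the current record is $q\geq1.809\Delta$ (for $\Delta\geq125$), due to Carlson and Vigoda~\cite{CV}.

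More is known when short cycles are excluded. For triangle-free graphs any constant larger than $\alpha^*\approx1.763$, the solution of $\alpha=\eu^{1/\alpha}$, is enough~\cite{HV06,CGSV,FGYZ,CLV}. Hayes and Vigoda~\cite{HV03} reached $(1+\eps)\Delta$ for girth at least $11$ and $\Delta=\Omega(\log n)$. Recent preprints of Jain, Mizgerd and Vigoda~\cite{JMV} and of Chen and Liu~\cite{CL} extend this to large constant degree and to girth five. Chen, Liu, Mani and Moitra~\cite{CLMM} reached $\Delta+3$ when the girth is large in terms of $\Delta$. All these results near $\Delta$ exclude $4$-cycles. In another direction, the asymptotic conjecture is known for line graphs~\cite{WZZ}.

\subsection*{Our results}
Our first result needs no assumption on the structure of the graph.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$ there exist $\Delta_0$ and $K$ such that the following holds for all integers $\Delta\geq\Delta_0$ and $q\geq(1+1/\eu+\eps)\Delta$. For any $n$-vertex graph $G$ of maximum degree at most $\Delta$, the Glauber dynamics on the proper $q$-colorings of $G$ has relaxation time at most $Kn$.
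\end{theorem}

Here $1+1/\eu<1.368$. The constant $K$ depends only on $\eps$, so $\Delta$ may grow with $n$.

\subsubsection*{Graphs with few triangles}
Theorem~\ref{thm:main} stops short of the conjectured constant $1$. We do reach it for triangle-free graphs, and in particular for all bipartite graphs.

\begin{theorem}\label{thm:triangle}
For every $\eps\in(0,1)$ there exist $\Delta_0$ and $K$ such that the following holds for all integers $\Delta\geq\Delta_0$ and $q\geq(1+\eps)\Delta$. Let $G$ be an $n$-vertex graph of maximum degree at most $\Delta$ in which each edge lies in at most $\eps^2\Delta/2$ triangles. Then the Glauber dynamics on the proper $q$-colorings of $G$ has relaxation time at most $Kn$.
\end{theorem}

\subsection*{Consequences for sampling and counting}
Let $\chi_G$ denote the chromatic polynomial of $G$.

\begin{corollary}\label{cor:alg}
Under the assumptions of either theorem, the mixing time of the Glauber dynamics is $O_\eps(n^2\log q)$, and it is $O(n\log n)$ when $\Delta$ and $q$ are fixed. Moreover, there is a fully polynomial randomized approximation scheme for $\chi_G(q)$.
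\end{corollary}

For even $q$ with $4\leq q<\Delta$ no such scheme exists for triangle-free graphs unless $\mathrm{NP}=\mathrm{RP}$, by a result of Galanis, \v{S}tefankovi\v{c} and Vigoda~\cite{GSV}. So for triangle-free graphs the constant $1$ is optimal for approximate counting by any method.

\subsection*{Approach}
One step of our proof resembles the method by which Bencs and Regts~\cite{BR} proved that chromatic zeros have modulus at most $4.25\Delta$. Their induction keeps track of two kinds of ratios: the \emph{vertex ratio}, which compares $G$ with $G-v$, and the \emph{edge ratio}, which compares $G$ with $G\setminus e$. An edge ratio differs from $1$ by a contraction term, which they express through vertex ratios. In turn, the edges at a vertex are removed one at a time, which gives a product of edge ratios.

We consider similar ratios at an integer $q$, for the edges joining $G$ to an extra vertex of a fixed color $c$. The contraction term is then exactly one vertex ratio times a product of inverse edge ratios; see Lemma~\ref{lem:expand}. If the vertex ratio did not vary along the recursion, this would be Weitz's recursion~\cite{Wei} for the hard-core model with fugacities $\lambda_v=\chi_{G-v}(q)/\chi_G(q)$. Thanks to the product over the edges, that recursion contracts when $\deg(v)\lambda_v<\eu$. The trivial bound $\lambda_v\leq1/(q-\Delta)$ then explains the constant $1+1/\eu$. A related recursion for colorings is due to Gamarnik and Katz~\cite{GK}, and hard-core distributions appear as models for color classes in Kahn's work on edge colorings~\cite{Kah}.

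Two difficulties remain. First, the vertex ratio does vary. A spectral gap shows that it varies little, but the gap is what we want to prove. We get around this with an induction in which a weak bound on the gap is available. This bound enters only through error terms that are negligible for large $\Delta$, and so it improves itself.

Second, the color classes are dependent, because they partition the vertex set. For the same reason, however, subtracting a number $a_v$ from the weights of all colors at $v$ does not change the variance of a weighted sum. A suitable choice of these numbers cancels the dependence to first order. We carry this out by comparing generators, as in Stein's method (cf.~\cite{BN,RR}), and obtain spectral independence in the sense of Anari, Liu and Oveis Gharan~\cite{ALO}.

\subsection*{Organization}
Section~\ref{sec:prelim} collects facts about the spectral gap. Section~\ref{sec:ratios} uses edge ratios to describe a single color class, and Section~\ref{sec:variance} combines the classes. In Section~\ref{sec:main} we prove a general criterion for rapid mixing and deduce the results above. Section~\ref{sec:remarks} discusses what is left open.

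\section{Preliminaries on the Glauber dynamics}\label{sec:prelim}
Throughout, $s:=q-\Delta\geq2$. We write $u\sim v$ for adjacency, $N(v)$ and $N[v]$ for the open and closed neighborhood, and $N(J)=\bigcup_{v\in J}N(v)$.

An \emph{instance} $(G,L)$ consists of a graph $G=(V,E)$ of maximum degree at most $\Delta$ and lists $L_v\subseteq[q]$ with $|L_v|\geq\deg(v)+s$. For example, we may take $L_v=[q]$ for all $v$. Let $Z(G,L)$ be the number of proper colorings $\sigma$ with $\sigma_v\in L_v$ for all $v$, and let $\mu$ be the uniform distribution on them. Unless indicated otherwise, expectations, variances and inner products refer to $\mu$. We write $\bE$ for expectation over auxiliary randomness.

Let $A_v$ be the set of colors in $L_v$ that $\sigma$ does not use on $N(v)$, so that $s\leq|A_v|\leq q$. Conditioning on $\sigma_{V\setminus S}$ yields an instance on $G[S]$, which we call a \emph{restriction} to $S$.

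Let $P_v$ be the conditional expectation given $\sigma_{V-v}$, and define
\[
Q_v=1-P_v,\qquad \cL_S=\sum_{v\in S}Q_v,\qquad \cL=\cL_V,\qquad \cE(F)=\langle F,\cL F\rangle=\sum_v\|Q_vF\|^2 .
\]
The operators $P_v$ and $Q_v$ are orthogonal projections. Any coloring can be turned into any other by recoloring single vertices: handle the vertices in order, and before giving a vertex its target color, recolor the neighbors that have this color. Applied to restrictions, this shows that $\ker\cL_S$ consists of the functions of $\sigma_{V\setminus S}$.

The \emph{Poincar\'e constant} of the instance is the least $K$ such that $\Var F\leq K\cE(F)$ for all $F$. This inequality is equivalent to $\cL^2\succeq\cL/K$. The Glauber dynamics has transition matrix $1-\cL/n$, so its relaxation time is $n$ times the Poincar\'e constant.

The next two lemmas use arguments familiar from quantum spin chains~\cite{FNW,Kna}.

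\begin{lemma}\label{lem:angle}
For distinct vertices $u,v$ and any $F$ we have
\[
\langle Q_uF,Q_vF\rangle\geq-\frac{\one_{u\sim v}}{s}\,\|Q_uF\|\,\|Q_vF\| .
\]
In particular, if $G$ has maximum degree at most $s/2$, then the Poincar\'e constant is at most $2$.
\end{lemma}
\begin{proof}
If $u\not\sim v$, then $Q_u$ and $Q_v$ commute and the inner product is nonnegative. Let $u\sim v$. By conditioning on the other vertices and using Cauchy--Schwarz, we may assume that $G$ is a single edge. Changing $\sigma_v$ changes the conditional law of $\sigma_u$ by at most $1/s$ in total variation, and vice versa. So $P_uP_v$ multiplies the oscillation of a function of $\sigma_v$ by at most $s^{-2}$.

By Jordan's lemma on two projections, $L^2(\mu)$ is an orthogonal sum of subspaces invariant under $P_u$ and $P_v$ of the following two types. Either the two projections commute on the subspace, or the subspace is a plane in which they project onto two distinct lines, at an angle $\alpha$ say. In the second case $\cos^2\alpha$ is an eigenvalue of $P_uP_v$ whose eigenfunction is a nonconstant function of $\sigma_v$. Thus $|\cos\alpha|\leq1/s$. The ranges of $Q_u$ and $Q_v$ in this plane make the same angle. Summing over the subspaces and using Cauchy--Schwarz gives the inequality.

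It follows that $\|\cL F\|^2\geq\sum_v(1-\deg(v)/s)\|Q_vF\|^2$, which proves the last claim.
\end{proof}

\begin{lemma}\label{lem:weak}
Let $K\geq1$ and $s\geq4K+4$. If all restrictions of an instance to proper subsets of $V$ have Poincar\'e constant at most $K$, then the instance has Poincar\'e constant at most $2K$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:angle} we may assume that $n=|V|>s/2\geq2K+2$. By assumption $\cL_{V-v}^2\succeq\cL_{V-v}/K$ for each $v$. Hence
\[
(n-2)\cL^2+\cL=\sum_v(\cL-Q_v)^2\succeq\frac{n-1}{K}\cL ,
\]
and so $\cL^2\succeq(\frac1K-\frac1{n-2})\cL\succeq\frac1{2K}\cL$.
\end{proof}

We call an instance \emph{$\eta$-spectrally independent} if
\[
\Var\Big(\sum_vf_v(\sigma_v)\Big)\leq\eta\sum_v\Var f_v(\sigma_v)\qquad\text{for all }f_v:[q]\to\mathbb R .
\]
The point of the next lemma is that the bound in its conclusion depends on neither $K$ nor $\Delta$. The first part of its proof is the usual local-to-global argument, cf.~\cite{ALO,CLV}.

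\begin{lemma}\label{lem:global}
Let $\eps\in(0,1)$, $K\geq1$ and $s\geq\eps\Delta$, and let $\Delta$ be sufficiently large in terms of $\eps$ and $K$. Suppose that an instance and all its restrictions are $\eta$-spectrally independent and have Poincar\'e constant at most $K$. Then the instance has Poincar\'e constant at most $5(2/\eps^2)^\eta$.
\end{lemma}
\begin{proof}
Fix $F$ and let $f_v=\E[F\mid\sigma_v]$. Since $\sum_v\Var f_v=\Cov(F,\sum_vf_v)$, Cauchy--Schwarz gives $\sum_v\Var f_v\leq\eta\Var F$. Write $\cV_S(F)=\E\Var(F\mid\sigma_{V\setminus S})$. The same argument in the restrictions to $S$, together with the law of total variance, gives
\[
\sum_{v\in S}\big(\cV_S(F)-\cV_{S-v}(F)\big)\leq\eta\,\cV_S(F).
\]
Let $S$ contain each vertex independently with probability $\theta$, and put $\phi(\theta)=\bE\,\cV_S(F)$. Taking expectations above gives $\theta\phi'(\theta)\leq\eta\phi(\theta)$. Hence $\Var F=\phi(1)\leq\theta^{-\eta}\phi(\theta)$. It remains to show that $\phi(\theta)\leq5\cE(F)$ for $\theta=\eps^2/2$.

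For fixed $S$ let $F_t=\eu^{-t\cL_S}F$, and let $x_v(t)=\|Q_vF_t\|^2$ for $v\in S$. By Lemma~\ref{lem:angle},
\[
x_v'=-2\sum_{u\in S}\langle Q_vF_t,Q_uF_t\rangle
\leq-2x_v+\frac{2\sqrt{x_v}}{s}\sum_{u\in N(v)\cap S}\sqrt{x_u}
\leq-x_v+\frac{\Delta}{s^2}\sum_{u\in N(v)\cap S}x_u .
\]
The off-diagonal coefficients of this linear system are nonnegative, so we may integrate it. Let $n_\ell(w)$ be the number of walks of length $\ell$ in $G[S\cup\{w\}]$ that start at $w$. Then
\[
\langle F_t,\cL_SF_t\rangle=\sum_{v\in S}x_v(t)\leq\eu^{-t}\sum_{w\in V}\|Q_wF\|^2\sum_{\ell\geq0}\frac{(t\Delta/s^2)^\ell}{\ell!}\,n_\ell(w).
\]
Each step of a walk either returns to one of at most $\ell$ earlier vertices or visits a new vertex, which lies in $S$ with probability $\theta$. So $\bE\,n_\ell(w)\leq\Delta^\ell\min\{1,\theta+\ell/\Delta\}^\ell$. Put $T=2\log(2K)$. As $\theta\Delta^2/s^2\leq1/2$, dominated convergence shows that
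\[
\bE\langle F_t,\cL_SF_t\rangle\leq(\eu^{-t/2}+o(1))\,\cE(F)\qquad(\Delta\to\infty),
\]
uniformly in $t\in[0,T]$, in $F$ and in the instance. Finally,
\[
\cV_S(F)=2\int_0^T\langle F_t,\cL_SF_t\rangle\,dt+\cV_S(F_T),\qquad \cV_S(F_T)\leq K\langle F_T,\cL_SF_T\rangle .
\]
Therefore $\phi(\theta)\leq(4+\frac12+o(1))\cE(F)$.
\end{proof}

\section{Edge ratios and the hard-core model}\label{sec:ratios}
Define the \emph{vertex ratio} of an instance at $v$ by
\begin{equation}\label{eq:lambda}
\lambda_v:=\frac{Z(G-v,L)}{Z(G,L)}=\E\frac1{|A_v|}\in\Big[\frac1q,\frac1s\Big].
\end{equation}
The equality holds because a coloring of $G-v$ has $|A_v|$ extensions to $G$.

In this section and the next we fix $\eps\in(0,1)$ and $K\geq1$, and assume that $(1+\eps)\Delta\leq q\leq3\Delta$. We only consider \emph{$(\eps,K)$-good} instances. By this we mean that the Poincar\'e constant is at most $K$ and that
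\begin{equation}\label{eq:condition}
\deg(v)\,\lambda_v\leq(1-\eps)\,\eu\qquad\text{for all }v\in V.
\end{equation}
The letter $C$ denotes constants that depend \emph{only on $\eps$}. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $\Delta\to\infty$. They may depend on $\eps$, $K$ and other parameters declared to be fixed, but are uniform in everything else. In particular they are uniform in $q$, in the instance and in its number of vertices.

We will often use
\[
\pi_v:=\frac{\lambda_v}{1+\lambda_v}\in\Big[\frac1{2q},\frac1s\Big]\qquad\text{and}\qquad\xi_v:=\frac1{\pi_v|A_v|}-1 .
\]
Note that $|\xi_v|\leq C$ and $\E\xi_v=\lambda_v$. Recoloring a vertex $u$ changes $|A_v|$ by at most $\one_{u\sim v}$, and thus changes $\xi_v$ by at most $C\one_{u\sim v}/\Delta$. So $\cE(\xi_v)\leq C/\Delta$, and the Poincar\'e inequality gives
\begin{equation}\label{eq:xi}
\E\xi_v^2=O(1/\Delta).
\end{equation}

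\subsection{The recursion}
Fix a color $c$. Let $V_c=\{v:c\in L_v\}$ and let $I_c=\{v:\sigma_v=c\}$. We compare $I_c$ with the \emph{hard-core model} $\nu_c$, which gives each independent set $I\subseteq V_c$ a probability proportional to $\prod_{v\in I}\lambda_v$. In both models, let $E_S$ be the event that the random set is disjoint from $S$. Given the colors of all other vertices, a vertex has color $c$ with probability at most $1/s$. Hence
\begin{equation}\label{eq:void}
\mu(E_S)\geq(1-1/s)^{|S|}\geq\eu^{-2|S|/s}.
\end{equation}
For $S\subseteq V$ and $v\in V_c\setminus S$ define
\[
R_{S,v}=\frac{\mu(E_S)}{\mu(E_{S\cup\{v\}})}-1,\qquad\hat R_{S,v}=\frac{\nu_c(E_S)}{\nu_c(E_{S\cup\{v\}})}-1 .
\]
To interpret these, form $G'$ by adding a vertex with list $\{c\}$ adjacent to $S\cup\{v\}$, and let $e$ be its edge to $v$. Then $1+R_{S,v}$ is the edge ratio $Z(G'\setminus e)/Z(G')$, and $R_{S,v}=Z(G'/e)/Z(G')$ is the contraction term.

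\begin{lemma}\label{lem:expand}
For $D\subseteq V$ and an independent set $J\subseteq D\cap V_c$ we have
\begin{equation}\label{eq:pattern}
\mu(I_c\cap D=J)=\E\Big[\one_{E_{D\cup N(J)}}\prod_{v\in J}\frac1{|A_v|-1}\Big],\qquad
\nu_c(I\cap D=J)=\nu_c(E_{D\cup N(J)})\prod_{v\in J}\lambda_v .
\end{equation}
Let $v\in V_c\setminus S$, let $u_1,\dots,u_d$ be its neighbors in $V_c\setminus S$, and put $S_i=S\cup\{v,u_1,\dots,u_{i-1}\}$. Then
\begin{equation}\label{eq:recursion}
R_{S,v}=\lambda_{S,v}\prod_{i=1}^d\frac1{1+R_{S_i,u_i}},\qquad
\hat R_{S,v}=\lambda_v\prod_{i=1}^d\frac1{1+\hat R_{S_i,u_i}},
\end{equation}
where $\lambda_{S,v}=\E[(|A_v|-1)^{-1}\mid E_{S\cup N[v]}]$.
\end{lemma}
Note that $\lambda_{S,v}$ is the vertex ratio at $v$ after $c$ has been removed from the lists on $S\cup N[v]$.
\begin{proof}
For the first identity, condition on $\sigma_{V\setminus J}$. Both sides vanish unless $c$ is absent from $(D\setminus J)\cup N(J)$. In that case the vertices $v\in J$ are colored independently and uniformly from sets $A_v$ containing $c$, and both sides equal $\prod_{v\in J}|A_v|^{-1}$. The second identity follows from the bijection $I\mapsto I\setminus J$.

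Taking $D=S\cup\{v\}$ and $J=\{v\}$ gives $R_{S,v}=\lambda_{S,v}\,\mu(E_{S_{d+1}})/\mu(E_{S_1})$. Now telescope, using $\mu(E_{S_{i+1}})/\mu(E_{S_i})=(1+R_{S_i,u_i})^{-1}$. The same argument applies to $\nu_c$.
\end{proof}

The recursion contracts after taking square roots. This change of variables is known from the hard-core model and repulsive gases, cf.~\cite{SSSY,MP}.

\begin{lemma}\label{lem:contract}
Let $d\leq\deg(v)$ and $\Phi(x)=\prod_{i=1}^d(1+x_i^2)^{-1/2}$. For $x,x'\in\mathbb R^d$ and $\lambda'\geq0$,
\[
\big|\sqrt{\lambda'}\,\Phi(x')-\sqrt{\lambda_v}\,\Phi(x)\big|\leq\big|\sqrt{\lambda'}-\sqrt{\lambda_v}\big|+(1-\eps/2)\|x'-x\|_\infty .
\]
\end{lemma}
\begin{proof}
We have $0<\Phi\leq1$ and
\[
\sum_i(\partial_i\Phi)^2=\Phi^2\sum_i\frac{x_i^2}{(1+x_i^2)^2}\leq\Phi^2\sum_i\log(1+x_i^2)=\Phi^2\log\frac1{\Phi^2}\leq\frac1\eu .
\]
So $|\Phi(x')-\Phi(x)|\leq\sqrt{d/\eu}\,\|x'-x\|_\infty$. By~\eqref{eq:condition}, $\sqrt{\lambda_vd/\eu}\leq1-\eps/2$.
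\end{proof}

\subsection{Two consequences}
The first consequence is a form of the known spectral independence of the hard-core model~\cite{ALO}.

\begin{lemma}\label{lem:hardcore}
For any $g\in\mathbb R^V$ we have $\Var_{\nu_c}\big(\sum_{v\in I}g_v\big)\leq\frac2{\eps s}\sum_vg_v^2$.
\end{lemma}
\begin{proof}
Let $\kappa\in[-1,1]^V$ and $t>0$, and replace each fugacity $\lambda_w$ by $\lambda_w\eu^{t\kappa_w}$. Let $M$ be the largest resulting change of any $\hat R_{S,v}^{1/2}$. By~\eqref{eq:recursion} and Lemma~\ref{lem:contract},
\[
M\leq s^{-1/2}(\eu^{t/2}-1)+(1-\eps/2)M .
\]
So the derivative of $\hat R_{\emptyset,v}^{1/2}$ at $t=0$ has modulus at most $1/(\eps\sqrt s)$. Since $\hat R_{\emptyset,v}\leq1/s$, the derivative of $\nu_c(v\in I)=\hat R_{\emptyset,v}/(1+\hat R_{\emptyset,v})$ has modulus at most $2/(\eps s)$. This derivative equals $\sum_w\kappa_w\Cov_{\nu_c}(\one_{v\in I},\one_{w\in I})$. Thus the absolute row sums of the covariance matrix are at most $2/(\eps s)$, and hence so are its eigenvalues.
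\end{proof}

The second consequence is that $I_c$ is close to $\nu_c$ on any set of $O(\Delta)$ vertices.

\begin{proposition}\label{prop:local}
There is $\tau=o(1)$ such that for every color $c$, every $D\subseteq V$ and every function $\zeta:2^V\to[-1,1]$ for which $\zeta(I)$ depends only on $I\cap D$,
\[
|\E\zeta(I_c)-\E_{\nu_c}\zeta|\leq\tau\,(1+|D|/\Delta).
\]
\end{proposition}
\begin{proof}
Fix positive integers $m$ and $j$. The variables
\[
\omega_v=\frac{1}{\lambda_v(|A_v|-1)}=1+\xi_v+O(1/\Delta)
\]
are bounded by $C$, and $\E|\omega_v-1|=o(1)$ by~\eqref{eq:xi}. With~\eqref{eq:void} this gives
\begin{equation}\label{eq:omega}
\E\Big[\prod_{v\in J}\omega_v\Bigm|E_S\Big]=1+o(1)\qquad\text{for }|S|\leq m\Delta,\ |J|\leq j .
\end{equation}
As $m$ is arbitrary, we also get $\lambda_{S,v}=(1+o(1))\lambda_v$ for $|S|\leq m\Delta$. Define
\[
\delta(m)=\limsup_{\Delta\to\infty}\ \sup\ \sqrt s\,\big|R_{S,v}^{1/2}-\hat R_{S,v}^{1/2}\big| ,
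\]
where the supremum is over all admissible $q$, all good instances, and all $c,S,v$ with $|S|\leq m\Delta$. Both ratios lie in $[0,1/(s-1)]$, so $\delta(m)\leq1$. The sets in~\eqref{eq:recursion} satisfy $|S_i|\leq|S|+\Delta$, so Lemma~\ref{lem:contract} gives $\delta(m)\leq(1-\eps/2)\delta(m+1)$. It follows that $\delta(m)=0$ for every $m$.

Thus $R_{S,v}-\hat R_{S,v}=o(1/\Delta)$ for $|S|\leq m\Delta$. Adding the vertices of $S\cap V_c$ one at a time, we find $\mu(E_S)=(1+o(1))\nu_c(E_S)$ for $|S|\leq m\Delta$. We insert this and~\eqref{eq:omega}, with $m+j$ in place of $m$, into~\eqref{eq:pattern} and obtain
\[
\mu(I_c\cap D=J)=(1+o(1))\,\nu_c(I\cap D=J)\qquad\text{for }|D|\leq m\Delta,\ |J|\leq j .
\]
In both models each vertex lies in the random set with probability at most $1/s$. By Markov's inequality the sets $J$ with $|J|>j$ have total probability at most $m/(\eps j)$. As $j$ is arbitrary, $|\E\zeta(I_c)-\E_{\nu_c}\zeta|=o(1)$ for $|D|\leq m\Delta$.

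For $|D|>m\Delta$ the difference is at most $2\leq\frac2m(1+|D|/\Delta)$. So the smallest valid $\tau$ satisfies $\limsup\tau\leq2/m$ for every $m$.
\end{proof}

\section{Spectral independence}\label{sec:variance}
We keep the conventions of the previous section. Our goal is the following proposition, in which $\eta$ does not depend on $K$.

\begin{proposition}\label{prop:SI}
If $\Delta$ is sufficiently large in terms of $\eps$ and $K$, then every $(\eps,K)$-good instance is $\eta$-spectrally independent with $\eta=7\eps^{-2}\eu^{2/\eps}$.
\end{proposition}

\subsection{The hard-core dynamics}
For $\psi:2^V\to\mathbb R$ let $\nabla_v\psi(I)=\psi(I\cup\{v\})-\psi(I\setminus\{v\})$. Let $B_{v,c}(I)$ be the indicator that $v\in V_c$ and $I\cap N(v)=\emptyset$. Under $\mu$, a function on $2^V$ that is associated with the color $c$ is always evaluated at $I_c$. For example, $B_{v,c}=\one_{c\in A_v}$.

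Consider a function of the form $F=\sum_cF_c(I_c)$. If $\sigma_{V-v}$ is fixed, then its value at $\sigma_v=c$ is a constant plus $\nabla_vF_c$. Therefore
\begin{equation}\label{eq:additive}
Q_vF=\sum_c\Big(\one_{v\in I_c}-\frac{B_{v,c}}{|A_v|}\Big)\nabla_vF_c,\qquad
\cE(F)\leq\frac1s\sum_{v,c}\E\big[B_{v,c}(\nabla_vF_c)^2\big].
\end{equation}
We compare $\cL$ with the operators
\[
\cH_c\psi=\sum_{v\in V}(\one_{v\in I}-\pi_vB_{v,c})\nabla_v\psi .
\]
The semigroup $\eu^{-t\cH_c}$ belongs to the following process on $2^V$. Each vertex $v$ has a Poisson clock of rate $1$, and each ring is independently \emph{active} with probability $\pi_v$. At a ring, $v$ is put in $I$ if the ring is active and $B_{v,c}(I)=1$, and it is taken out of $I$ otherwise. This process preserves the support of $\nu_c$, and there it is the heat-bath dynamics of $\nu_c$. So $\cH_c$ is self-adjoint and positive semidefinite on $L^2(\nu_c)$, with
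\begin{equation}\label{eq:dirichlet}
\langle\psi',\cH_c\psi\rangle_{\nu_c}=\sum_v\pi_v(1-\pi_v)\,\E_{\nu_c}[B_{v,c}\nabla_v\psi'\,\nabla_v\psi].
\end{equation}
We identify $g\in\mathbb R^V$ with the function $I\mapsto\sum_{w\in I}g_w$, and write $|g|^2=\sum_wg_w^2$.

\begin{lemma}\label{lem:envelope}
Fix $T\geq1$. For each color $c$ and each $g\in\mathbb R^V$ there are numbers $b_v,\beta_{uv}\geq0$ such that for all $t\in[0,T]$ the functions $y_v=B_{v,c}\nabla_v\eu^{-t\cH_c}g$ satisfy the following.
\begin{itemize}
\item[(i)] $|y_v|\leq b_v$ and $|\nabla_uy_v|\leq\beta_{uv}$ everywhere.
\item[(ii)] $\sum_vb_v^2=O(|g|^2)$, $\ \sum_{u,v}\beta_{uv}^2=O(\Delta|g|^2)$ and $\sum_u(\sum_v\beta_{uv})^2=O(\Delta^2|g|^2)$.
\item[(iii)] $|\E y_v^j-\E_{\nu_c}y_v^j|\leq2\tau b_v^j$ for $j=1,2$, with $\tau$ as in Proposition~\ref{prop:local}.
\end{itemize}
\end{lemma}
\begin{proof}
Let the clocks run on the whole real line. Let $\zeta_w(I)$ be the indicator that $w$ is occupied at time $t$ when the process starts from $I$ at time $0$. Thus $\eu^{-t\cH_c}g=\sum_wg_w\bE\zeta_w$.

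Starting with $D=\{w\}$, read the rings backwards from time $t$ to time $t-T$. At each active ring of a vertex $u\in D$, add $N(u)$ to $D$. Call the final set $D_w$; its law does not depend on $t$. Given the rings, $\zeta_w(I)$ depends only on $I\cap D_w$. Put
\[
z_w=1+|D_w|/\Delta,\qquad M_{vw}=\bE[\one_{v\in D_w}z_w].
\]
During the exploration each $u\in D$ causes a jump at rate at most $1/s$, and a jump increases $z=1+|D|/\Delta$ by at most $1$. So, as a function of the elapsed time, $m_v=\bE[\one_{v\in D}z]$ satisfies
\[
m_v'\leq\frac1s\bE\Big[\one_{v\in D}|D|+\sum_{u\sim v}\one_{u\in D}(z+1)\Big]\leq\frac\Delta sm_v+\frac2s\sum_{u\sim v}m_u .
\]
Let $\mathsf A$ be the adjacency matrix of $G$. It follows that $M\leq2\eu^{T\Delta/s}\exp(2T\mathsf A/s)$ entrywise, so $M$ has operator norm at most $2\eu^{3T/\eps}$. Define
\[
b_v=\sum_wM_{vw}|g_w|,\qquad b_{uv}=\sum_w\bE[\one_{u,v\in D_w}]\,|g_w|,\qquad\beta_{uv}=\one_{u\sim v}b_v+2b_{uv}.
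\]
Item (i) follows from $|\nabla_v\zeta_w|\leq\one_{v\in D_w}$, $|\nabla_u\nabla_v\zeta_w|\leq2\cdot\one_{u,v\in D_w}$ and $|\nabla_uB_{v,c}|\leq\one_{u\sim v}$.

The bound on $M$ gives the first part of (ii). We also have $b_{uv}=b_{vu}\leq b_v$ and $\sum_ub_{uv}\leq\Delta b_v$. Hence $\sum_u\beta_{uv}^2\leq9\Delta b_v^2$ and $\sum_v\beta_{uv}\leq\sum_{v\sim u}b_v+2\Delta b_u$, which give the other two parts.

For (iii), write $y_v=\sum_wg_w\bE[B_{v,c}\nabla_v\zeta_w]$. The function $B_{v,c}\nabla_v\zeta_w$ is bounded in modulus by $\one_{v\in D_w}$ and depends only on $D=D_w\cup N(v)$, for which $1+|D|/\Delta\leq2z_w$. Proposition~\ref{prop:local} now gives the case $j=1$. For $j=2$, take an independent copy of the clocks and write
\[
y_v^2=\sum_{w,w'}g_wg_{w'}\,\bE[B_{v,c}\nabla_v\zeta_w\nabla_v\zeta'_{w'}].
\]
The same argument applies, since $D=D_w\cup D'_{w'}\cup N(v)$ satisfies $1+|D|/\Delta\leq z_w+z'_{w'}\leq2z_wz'_{w'}$.
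\end{proof}

\subsection{Proof of Proposition~\ref{prop:SI}}
Let $f=(f_{v,c})\in\mathbb R^{V\times[q]}$ satisfy $\sum_{v,c}f_{v,c}^2=q$, and let $F=\sum_vf_{v,\sigma_v}$. We will show that
\begin{equation}\label{eq:goal}
\Var F\leq7\eps^{-2}.
\end{equation}
This is enough. Indeed, in the definition of spectral independence we may assume that $\E f_{v,\sigma_v}=0$ and that $f_{v,c}=0$ for $c\notin L_v$, and we may rescale $f$. For $c\in L_v$ we have $\mu(\sigma_v=c)\geq\mu(E_{N(v)})/q\geq\eu^{-2/\eps}/q$ by~\eqref{eq:void}. So in this case $\sum_v\Var f_{v,\sigma_v}\geq\eu^{-2/\eps}$.

Fix $T\geq1$, to be chosen at the end in terms of $\eps$ and $K$. Recall that the constants $C$ depend on neither $T$ nor $K$.

\subsubsection*{Shifting the weights}
For an array $h\in\mathbb R^{V\times[q]}$ write $h_c=(h_{v,c})_{v\in V}$. Consider the symmetric positive semidefinite form
\[
\Gamma(h,h')=\sum_c\big\langle h_c,(1-\eu^{-T\cH_c})h'_c\big\rangle_{\nu_c}.
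\]
By Lemma~\ref{lem:hardcore}, $\Gamma(f,f)\leq\sum_c\Var_{\nu_c}f_c\leq2q/(\eps s)\leq6\eps^{-2}$. Among all arrays of the form $g_{v,c}=f_{v,c}-a_v$ with $a\in\mathbb R^V$, take the one that minimizes $\Gamma(g,g)+|a|^2/T$. Comparing with $a=0$ gives
\begin{equation}\label{eq:min}
\Gamma(g,g)+|a|^2/T\leq\Gamma(f,f)\leq6\eps^{-2}.
\end{equation}
In particular $\sum_c|g_c|^2=O(\Delta)$. Let $b_{v,c}$ and $\beta_{uv,c}$ be the numbers that Lemma~\ref{lem:envelope} provides for $g_c$. They satisfy
\begin{equation}\label{eq:sums}
\sum_{v,c}b_{v,c}^2=O(\Delta),\qquad\sum_{u,v,c}\beta_{uv,c}^2=O(\Delta^2),\qquad\sum_{u,c}\Big(\sum_v\beta_{uv,c}\Big)^2=O(\Delta^3).
\end{equation}
Define
\[
\varphi_c=\int_0^T\eu^{-t\cH_c}g_c\,dt,\qquad\psi_c=\eu^{-T\cH_c}g_c,\qquad\bar y_{v,c}=B_{v,c}\nabla_v\varphi_c .
\]
Then $\cH_c\varphi_c=g_c-\psi_c$. Integrating the bounds of Lemma~\ref{lem:envelope} over $t$ gives
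\begin{equation}\label{eq:ybar}
|\bar y_{v,c}|\leq Tb_{v,c},\qquad|\nabla_u\bar y_{v,c}|\leq T\beta_{uv,c},\qquad|\E\bar y_{v,c}-\E_{\nu_c}\bar y_{v,c}|\leq2T\tau b_{v,c}.
\end{equation}
By~\eqref{eq:dirichlet}, every array $h$ satisfies
\begin{equation}\label{eq:Gamma}
\Gamma(h,g)=\sum_c\langle h_c,\cH_c\varphi_c\rangle_{\nu_c}=\sum_{v,c}\pi_v(1-\pi_v)\,h_{v,c}\,\E_{\nu_c}\bar y_{v,c}.
\end{equation}
At the minimum the derivative with respect to $a_v$ vanishes, which means that
\begin{equation}\label{eq:stationary}
\pi_v(1-\pi_v)\sum_c\E_{\nu_c}\bar y_{v,c}=a_v/T .
\end{equation}

\subsubsection*{The decomposition}
Consider the following functions of the coloring:
\[
U=\sum_c\varphi_c,\qquad H=\sum_c\psi_c,\qquad Y_v=\pi_v\sum_c\bar y_{v,c},\qquad W=\sum_v\xi_vY_v .
\]
Since $1/|A_v|=\pi_v(1+\xi_v)$, the identity in~\eqref{eq:additive} gives $\cL U=\sum_c\cH_c\varphi_c-W$. Since the color classes partition $V$, we have $\sum_cg_c(I_c)=F-\sum_va_v$. Hence $F-\sum_va_v=\cL U+H+W$, and so
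\begin{equation}\label{eq:decomposition}
\Var F=\langle F,\cL U\rangle+\Cov(F,H)+\Cov(F,W).
\end{equation}
We bound these terms in four steps.

\subsubsection*{Step 1: the functions $Y_v$}
By~\eqref{eq:ybar} and~\eqref{eq:stationary},
\[
|\E Y_v|\leq\frac{2|a_v|}T+\frac{2T\tau}s\sum_cb_{v,c}.
\]
Using Cauchy--Schwarz, \eqref{eq:min} and~\eqref{eq:sums}, we get $\sum_v(\E Y_v)^2\leq C/T+O(\tau^2)$. By the Poincar\'e inequality, \eqref{eq:additive} and~\eqref{eq:ybar},
\[
\sum_v\Var Y_v\leq\frac{KT^2}{s^3}\sum_{u,v,c}\beta_{uv,c}^2=O(1/\Delta).
\]
Together these give
\begin{equation}\label{eq:Y}
\sum_v\E Y_v^2\leq C/T+o(1).
\end{equation}

\subsubsection*{Step 2: the function $W$}
Let $\sigma$ have law $\mu$, and let $\sigma'$ arise from it by resampling the color of $u$. Then $\|Q_uW\|^2=\frac12\E(W(\sigma)-W(\sigma'))^2$. We write $W(\sigma)-W(\sigma')=X_u+X'_u$ with
\[
X_u=\sum_v\big(\xi_v(\sigma)-\xi_v(\sigma')\big)Y_v(\sigma),\qquad
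X'_u=\sum_v\xi_v(\sigma')\big(Y_v(\sigma)-Y_v(\sigma')\big).
\]
We have $|X_u|\leq\frac C\Delta\sum_{v\sim u}|Y_v(\sigma)|$, so $\sum_u\E X_u^2\leq C\sum_v\E Y_v^2$ by Cauchy--Schwarz.

Only the classes of the colors $\sigma_u$ and $\sigma'_u$ can change, and only at $u$. So by~\eqref{eq:ybar},
\[
|X'_u|\leq\frac Ts\sum_v|\xi_v(\sigma')|\,\beta_{uv,\sigma_u}+\frac Ts\sum_v\Big(|\xi_v(\sigma)|+\frac C\Delta\Big)\beta_{uv,\sigma'_u}.
\]
Given $\sigma'$, each value of $\sigma_u$ has probability at most $1/s$, and the same holds with $\sigma$ and $\sigma'$ interchanged. By Minkowski's inequality and~\eqref{eq:xi},
\[
\E(X'_u)^2\leq\frac{T^2}{s^3}\,O(1/\Delta)\sum_c\Big(\sum_v\beta_{uv,c}\Big)^2 .
\]
By~\eqref{eq:sums} the sum of these bounds over $u$ is $O(1/\Delta)$. With~\eqref{eq:Y} we conclude that $\cE(W)\leq C/T+o(1)$.

\subsubsection*{Step 3: the function $H$}
We apply~\eqref{eq:additive}, then Lemma~\ref{lem:envelope}(iii) with $j=2$ and~\eqref{eq:sums}, and then~\eqref{eq:dirichlet}. This gives
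\[
\cE(H)\leq\frac1s\sum_{v,c}\E_{\nu_c}\big[B_{v,c}(\nabla_v\psi_c)^2\big]+o(1)\leq C\sum_c\langle\psi_c,\cH_c\psi_c\rangle_{\nu_c}+o(1).
\]
For $x\geq0$ we have $x\eu^{-2Tx}\leq(1-\eu^{-Tx})/T$. By the spectral theorem the last sum is therefore at most $\Gamma(g,g)/T$. So $\cE(H)\leq C/T+o(1)$ by~\eqref{eq:min}.

\subsubsection*{Step 4: the main term}
Let $\bar f_v=|A_v|^{-1}\sum_{c\in A_v}f_{v,c}$, and note that $\sum_v\bar f_v^2\leq q/s\leq C$. Computing the covariance of $F$ and $U$ given $\sigma_{V-v}$ for each $v$, we find
\[
\langle F,\cL U\rangle=\sum_{v,c}\pi_vf_{v,c}\,\E[(1+\xi_v)\bar y_{v,c}]-\sum_v\E[(1+\xi_v)\bar f_vY_v].
\]
By Cauchy--Schwarz and~\eqref{eq:Y}, the second sum has modulus at most $C/\sqrt T+o(1)$. By~\eqref{eq:xi} and~\eqref{eq:ybar},
\[
\big|\E[(1+\xi_v)\bar y_{v,c}]-(1-\pi_v)\E_{\nu_c}\bar y_{v,c}\big|\leq o(1)\,b_{v,c}.
\]
Moreover $\sum_{v,c}\pi_v|f_{v,c}|b_{v,c}=O(1)$ by~\eqref{eq:sums}. So by~\eqref{eq:Gamma} the first sum equals $\Gamma(f,g)+o(1)$. Finally, $\Gamma(f,g)\leq\sqrt{\Gamma(f,f)\Gamma(g,g)}\leq6\eps^{-2}$.

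\subsubsection*{Conclusion}
By~\eqref{eq:additive} we have $\cE(F)\leq q/s\leq C$. The Poincar\'e inequality gives $|\Cov(F,H)|\leq K\sqrt{\cE(F)\cE(H)}$, and likewise for $W$. Inserting Steps 2--4 into~\eqref{eq:decomposition} yields
\[
\Var F\leq6\eps^{-2}+CK/\sqrt T+o(1).
\]
Choose $T$ so that $CK/\sqrt T\leq1/2$, and then let $\Delta$ be so large that the last term is at most $1/2$. This proves~\eqref{eq:goal}.\qed

\section{Bounds on the relaxation time}\label{sec:main}
We can now reduce rapid mixing to a bound on the vertex ratios. Both theorems from the introduction will follow by checking this bound.

\begin{theorem}\label{thm:general}
For every $\eps\in(0,1)$ there exist $\Delta_0$, $K$ and $\eta$ with the following property. Let $\Delta\geq\Delta_0$ and $(1+\eps)\Delta\leq q\leq3\Delta$. Let $\mathcal G$ be a class of graphs of maximum degree at most $\Delta$ that is closed under taking induced subgraphs. Suppose that
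\[
\deg(v)\,\frac{Z(G-v,L)}{Z(G,L)}\leq(1-\eps)\,\eu
\]
for every instance $(G,L)$ with $G\in\mathcal G$ and every vertex $v$. Then every such instance is $\eta$-spectrally independent and has Poincar\'e constant at most $K$.
\end{theorem}
\begin{proof}
Put $\eta=7\eps^{-2}\eu^{2/\eps}$ and $K=5(2/\eps^2)^\eta$. Choose $\Delta_0$ such that $\eps\Delta_0\geq4K+4$ and such that Lemma~\ref{lem:global} and Proposition~\ref{prop:SI} apply with $2K$ in place of $K$.

We use induction on the number of vertices; the empty graph is trivial. Consider an instance with $G\in\mathcal G$. By induction, its restrictions to proper subsets are $\eta$-spectrally independent and have Poincar\'e constant at most $K$. By Lemma~\ref{lem:weak} its own Poincar\'e constant is at most $2K$, so it is $(\eps,2K)$-good. Proposition~\ref{prop:SI} shows that it is $\eta$-spectrally independent. Lemma~\ref{lem:global} now improves the bound on its Poincar\'e constant from $2K$ to $K$.
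\end{proof}

If $q>3\Delta$, then the Poincar\'e constant is at most $2$ by Lemma~\ref{lem:angle}. In the proofs of Theorems~\ref{thm:main} and~\ref{thm:triangle} we may therefore assume that $q\leq3\Delta$.

\subsection{Bounds for all graphs}
Here~\eqref{eq:lambda} is all we need.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Every instance satisfies
\[
\deg(v)\lambda_v\leq\frac\Delta s\leq\frac\eu{1+\eu\eps}\leq(1-\eps/2)\,\eu .
\]
Apply Theorem~\ref{thm:general}, with $\eps/2$ in place of $\eps$, to the class of all graphs of maximum degree at most $\Delta$, and take $L_v=[q]$ for all $v$.
\end{proof}

\subsection{Bounds for graphs with few triangles}
In a sparse neighborhood colors are repeated, which makes the vertex ratio smaller. We quantify this with a standard use of the AM--GM inequality, cf.~\cite{HV06}.

\begin{lemma}\label{lem:sparse}
Let $(G,L)$ be an instance in which each edge lies in at most $t$ triangles. For every vertex $v$,
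\[
\lambda_v\leq\frac1{|L_v|}\exp\Big(\frac{\deg(v)}{|L_v|}\cdot\frac{s+t}{s-1}\Big).
\]
\end{lemma}
\begin{proof}
The number $1/\lambda_v$ is the expectation of $|A_v|$ in a uniformly random coloring of $(G-v,L)$. Condition on the colors outside $N[v]$. This leaves an instance on $G[N(v)]$ with lists $L'_u$ and degrees $t_u\leq t$, where $m_u:=|L'_u|-t_u\geq s$. Given all other colors, $u$ gets the color $c$ with probability at most $\one_{c\in L'_u}/m_u$. So a color $c\in L_v$ lies in $A_v$ with probability at least $p_c=\prod_{u:\,c\in L'_u}(1-1/m_u)$. Now
\[
\prod_{c\in L_v}p_c\geq\prod_{u\sim v}\Big(1-\frac1{m_u}\Big)^{m_u+t}\geq\exp\Big(-\sum_{u\sim v}\frac{m_u+t}{m_u-1}\Big)\geq\exp\Big(-\deg(v)\frac{s+t}{s-1}\Big).
\]
The lemma follows from $\sum_{c\in L_v}p_c\geq|L_v|(\prod_{c\in L_v}p_c)^{1/|L_v|}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triangle}]
Let $t=\eps^2\Delta/2\leq\eps s/2$. For large $\Delta$ we have $(s+t)/(s-1)\leq1+\eps$. In every instance $\deg(v)/|L_v|\leq\Delta/(\Delta+s)\leq1/(1+\eps)$. So Lemma~\ref{lem:sparse} gives
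\[
\deg(v)\lambda_v\leq\frac{\eu}{1+\eps}\leq(1-\eps/2)\,\eu .
\]
The assumption on triangles passes to subgraphs, so Theorem~\ref{thm:general} applies with $\eps/2$ in place of $\eps$.
\end{proof}

\subsection{Sampling and counting}
The remaining claims follow by known arguments.

\begin{proof}[Proof of Corollary~\ref{cor:alg}]
The transition matrix is positive semidefinite and there are at most $q^n$ states. So a relaxation time of at most $Kn$ implies a mixing time of at most $\lceil Kn\log(4q^n)\rceil$.

Now fix $\Delta$ and $q$. For $q>3\Delta$ the bound $O(n\log n)$ is due to Jerrum~\cite{Jer}. For $q\leq3\Delta$ we use the following theorem of Chen, Liu and Vigoda~\cite{CLV}. Consider a spin system on an $n$-vertex graph of maximum degree at most $\Delta$. Suppose that in all its restrictions the Glauber dynamics is irreducible, all nonzero vertex marginals are at least $p$, and $\eta$-spectral independence holds. Then the mixing time is $O_{\Delta,p,\eta}(n\log n)$. These assumptions hold with $p=\eu^{-2\Delta/s}/q$, by~\eqref{eq:void} and Theorem~\ref{thm:general}.

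For counting we use the reduction from~\cite{Jer}. Deleting the edges one at a time expresses $\chi_G(q)/q^n$ as a product of ratios $\chi_{G'}(q)/\chi_{G'\setminus e}(q)$ for subgraphs $G'$ of $G$. Such a ratio is the probability that the ends of $e$ get different colors in a random coloring of $G'\setminus e$, and it is at least $1-1/s\geq1/2$. Our assumptions pass to subgraphs, so each ratio can be estimated by sampling.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}
We have proved the asymptotic form of the conjecture for graphs with few triangles, but not for all graphs. For the complete graph $K_{\Delta+1}$ we have $\lambda_v=1/(q-\Delta)$, so Theorem~\ref{thm:general} cannot give a constant below $1+1/\eu$ in general. Yet the hard-core model on a clique has no phase transition. Condition~\eqref{eq:condition} was needed only for Lemma~\ref{lem:hardcore} and Proposition~\ref{prop:local}. Proofs of these two statements that take advantage of dense neighborhoods would thus improve Theorem~\ref{thm:main}.

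Our value of $\Delta_0$ is very large, and we obtain nothing new for small degrees or for $q=\Delta+o(\Delta)$. In particular the conjecture for $q\geq\Delta+2$ remains open, even for triangle-free graphs.

Finally, the counting algorithm of Corollary~\ref{cor:alg} is randomized, whereas zero-free regions as in~\cite{BR} lead to deterministic algorithms. Our arguments use positivity throughout and do not give such a region. It would be interesting to know whether $\chi_G(q)$ can be approximated deterministically in the same range of $q$.

\end{document}
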